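\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{\rm mod}\,\,#1)}
\DeclareMathOperator{\mes}{mes}
\def\E{{\mathbb E}}\def\N{{\mathbb N}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\calA{{\mathcal A}}\def\calE{{\mathcal E}}\def\calP{{\mathcal P}}
\def\calR{{\mathcal R}}\def\calS{{\mathcal S}}
\def\bfh{{\mathbf h}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[Prime paucity in Vinogradov's system]{Prime paucity in Vinogradov's system\\
at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When $k\ge 3$, let $I_{s,k}(X)$ count the solutions of
\[
x_1^j+\ldots +x_s^j=y_1^j+\ldots +y_s^j\quad (1\le j\le k)
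\]
in primes not exceeding $X$. We prove that $I_{s,k}(X)\sim s!\,\pi(X)^s$ for
$1\le s\le k(k+1)/2$. This range is best possible, and includes the critical exponent. The
proof applies a sieve to the translates of each non-diagonal solution, and depends on a
large values estimate for Weyl sums that is sharp to within an arbitrarily small power of a
logarithm.
\end{abstract}
\maketitle

\section{Introduction}
Let $J_{s,k}(X)$ be the number of solutions of the Vinogradov system
\begin{equation}\label{1.1}
x_1^j+\ldots +x_s^j=y_1^j+\ldots +y_s^j\quad (1\le j\le k)
\end{equation}
in integers with $1\le x_i,y_i\le X$, and put $K=k(k+1)/2$. The main conjecture, proved by
Wooley \cite{Woo2016} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG2016} for
$k\ge 4$ (see also \cite{Woo2019}), states that
\begin{equation}\label{1.2}
J_{s,k}(X)\ll X^{s+\eps}+X^{2s-K+\eps}.
\end{equation}
For $s>K$ the circle method turns (\ref{1.2}) into an asymptotic formula, and by the methods
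of Hua \cite{Hua1965} it does so also when the variables are prime. For $s\le K$ one meets
the convexity barrier: the diagonal solutions, in which the $y_i$ are a permutation of the
$x_i$, are at least as numerous as those predicted by the product of local densities. An
asymptotic formula then calls for more than square-root cancellation. Newton's identities
supply one for $s\le k$, and Vaughan and Wooley \cite{VW1995, VW1997} obtained one for
$s=k+1$. In this paper we treat the whole of the range $s\le K$ for prime variables.

Write $I_{s,k}(X)$ for the number of solutions of (\ref{1.1}) in primes not exceeding $X$.
Equivalently, with $e(z)=e^{2\pi iz}$ and with $\varpi$ running over primes,
\[
I_{s,k}(X)=\int_{[0,1)^k}\Bigl|\sum_{\varpi\le X}e(\alpha_1\varpi+\ldots
+\alpha_k\varpi^k)\Bigr|^{2s}\,{\rm d}\alpha .
\]

\begin{theorem}\label{theorem1.1}
Suppose that $k\ge 3$ and $1\le s\le k(k+1)/2$. Then
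\[
I_{s,k}(X)=s!\,\pi(X)^s\left(1+O\bigl((\log X)^{\eps-k-1}\bigr)\right).
\]
When $s=K$, the number of solutions of \eqref{1.1} in $2K$ distinct primes not exceeding $X$
is $O\bigl(X^K(\log X)^{1+\eps-2K}\bigr)$.
\end{theorem}

The range of $s$ cannot be enlarged, since Cauchy's inequality gives
$I_{s,k}(X)\gg \pi(X)^{2s}X^{-K}$. The second conclusion exceeds the order of magnitude
$X^K(\log X)^{-2K}$ suggested by the major arcs only by a factor $(\log X)^{1+\eps}$. Another
application of Cauchy's inequality shows that, for $s\le K$, the number of vectors
$(n_1,\ldots ,n_k)$ of the shape $n_j=\varpi_1^j+\ldots +\varpi_s^j$, with $\varpi_i\le X$, is
asymptotic to $\pi(X)^s/s!$.

We use nothing about the primes beyond their density and an upper bound sieve.

\begin{theorem}\label{theorem1.2}
Let $k\ge 3$ and $\kappa>1/K$, and let $\calP$ be a set of primes with
\[
\sum_{\varpi\in \calP,\ \varpi\le Y}1/\varpi\ge \kappa\log\log Y-O(1).
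\]
Suppose that $\calA\subseteq \N$ contains no proper multiple of a prime in $\calP$, and that
its counting function satisfies $A(X)\gg X(\log X)^{-\kappa}$. Then for $1\le s\le K$, the
number of solutions of \eqref{1.1} in $\calA\cap [1,X]$ is asymptotic to $s!\,A(X)^s$.
\end{theorem}

For instance, one may take $\calA$ to be the set of sums of two coprime squares.

That a restriction to primes can force diagonal behaviour was observed for sums of two squares
by Erd\H os \cite{Erd1938}, and was made precise by Blomer and Br\"udern \cite{BB2008}. There
the solutions may be parametrised and the parameters sifted. No such parametrisation of
(\ref{1.1}) is available, but translation invariance provides one free parameter. Sifting it
saves a factor $(\log X)^{2s}$ on solutions with distinct coordinates, whereas the diagonal
loses only $(\log X)^s$. This gain is overwhelmed by the factor $X^\eps$ in (\ref{1.2}), and
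so most of our labour goes into the bound
\begin{equation}\label{1.3}
J_{K,k}(X)\ll X^K(\log X)^{1+\eps}.
\end{equation}
We make no claim to an asymptotic formula for $J_{K,k}(X)$ itself.

Decoupling with logarithmic losses was obtained for the parabola by Guth, Maldague and Wang
\cite{GMW2024}, and refined by Guo, Li and Yung \cite{GLY2021} and by Li and Yung
\cite{LY2026}. Their high-low method was carried over to the moment curve, with a loss of
$\eps$ in the exponent, by Guth and Maldague \cite{GM2023}, and \S4 below is an argument of
this type. We also use refined decoupling in the manner of Guth, Iosevich, Ou and Wang
\cite{GIOW2020}, the iteration of Pramanik and Seeger \cite{PS2007}, and the broad-narrow
dichotomy of Bourgain and Guth \cite{BG2011}. The orthogonality in \S3 arises because a shift
moves every frequency having non-zero linear component. This is the device applied to
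inhomogeneous Vinogradov systems by Brandes and Hughes \cite{BH2022} and by Wooley
\cite{Woo2023}.

To prove (\ref{1.3}) we split a large Weyl sum into arithmetic progressions. The decoupling
inequalities that we need are collected in \S2, and in \S3 we show that the associated square
function is nearly constant. In \S4 we treat the situation in which the pieces exhibit
substantial cancellation, and here we save a power. In \S5 we treat the remaining situation by a
counting argument that loses only a constant. These estimates are combined in \S6, and the
sieve is applied in \S7.

Throughout, we suppose that $k\ge 3$. Statements involving $\eps$ are claimed for every
$\eps>0$, and the value of $\eps$ may change from line to line. Implicit constants may depend
on $k$ and $\eps$, on any parameter shown as a subscript, and in \S7 on $\calA$ and $\calP$. We
write $\T=\R/\Z$, use $\mes$ for Haar probability measure on $\T^k$, and denote by $\E$ an
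average over a finite set. Integrals and norms are taken over $\T^k$ unless we indicate
otherwise.

\section{Auxiliary decoupling estimates}
We fix a prime $p>(2k)^3$, depending only on $k$. Since $p>k$, a polynomial in $\Z[1/p][x]$ of
degree at most $k$ is integer-valued only if its coefficients are integers. We identify
$\alpha\in \T^k$ with the polynomial $\alpha(x)=\alpha_1x+\ldots +\alpha_kx^k$, and for
$0\le a<p^j$ we put
\[
(T_{a,j}\alpha)(x)=\alpha(a+p^jx)-\alpha(a).
\]
Then $T_{a,j}$ is a measure-preserving endomorphism of $\T^k$, and
$T_{a,j}=T_{t,j-b}\circ T_{a_0,b}$ when $a=a_0+p^bt$. Its kernel $H_{a,j}$ has order $p^{Kj}$.
On writing $G_j=(p^{-j}\Z/\Z)^k$, we have $G_j\subseteq H_{a,j}\subseteq G_{kj}$.

A \emph{system of depth $j$} is a family of bounded measurable functions $F_a$ on $\T^k$,
indexed by the residues $a$ modulo $p^j$, for which
\begin{equation}\label{2.1}
F_a(\alpha+\rho)=e(\rho(a))F_a(\alpha)\quad (\rho\in H_{a,j}).
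\end{equation}
This property survives multiplication of $F_a$ by a function of $T_{a,j}\alpha$. For
$0\le i\le j$, the averages
\[
F_a^{(i)}=\E_{b\equiv a\mmod{p^i}}F_b
\]
form a system of depth $i$.

Put $\gamma_d(t)=(t,t^2,\ldots ,t^d)$, and define
\[
\Theta^d_{a,j}=\gamma_d(a)+\sum_{r=1}^dp^{jr}\gamma_d^{(r)}(a)\Z_p .
\]
This set is a union of residue classes modulo $p^{dj}$ in $\Z_p^d$.

\begin{lemma}\label{lemma2.1}
Let $2\le d\le k$. For each residue $a$ modulo $p^j$, let $F_a$ be a function on
$(p^{-dj}\Z/\Z)^d$ whose frequencies lie in $\Theta^d_{a,j}$. Then, with norms taken over this
group,
\begin{equation}\label{2.2}
\Bigl\|\sum_aF_a\Bigr\|_{d(d+1)}\ll p^{j\eps}\Bigl(\sum_a\|F_a\|_{d(d+1)}^2\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
This is the $p$-adic form of the decoupling theorem of \cite{BDG2016}, applied to functions
supported on $p^{-dj}\Z_p^d$ and periodic modulo $\Z_p^d$. See \cite[Theorem 6.1]{JL2024},
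which follows the argument of \cite{GLYZ2021}.
\end{proof}

The annihilator of $H_{a,j}$ in $\Z^k$ consists of the vectors
\begin{equation}\label{2.3}
\bfh=\sum_{r=1}^kc_rp^{jr}\gamma_k^{(r)}(a)/r!\quad (c_r\in \Z).
\end{equation}
Hence a system of depth $j$ satisfies (\ref{2.2}), with $d=k$, on every coset of $G_{kj}$. By
Minkowski's inequality it does so also on unions of such cosets, and on $\T^k$. Similarly,
suppose that $\phi:\Z^k\to \Q_p^d$ is additive, and that $F_a$ are functions on $\T^k$ all of
whose frequencies $\bfh$ satisfy $\phi(\bfh)\in \Theta^d_{a,j}$. Then (\ref{2.2}) holds with
norms over $\T^k$. To see this, apply the lemma to $y\mapsto F_a(\alpha+\phi^*y)$, where
$\phi^*:\Q_p^d\to \T^k$ is dual to $\phi$, and integrate over $\alpha$.

\begin{lemma}\label{lemma2.2}
Let $\delta>0$, and let $w$ be a natural number with $w\ge \delta j$. Given a system $(F_a)$
of depth $j$, let $\nu(\alpha)$ be the number of $a$ for which $\alpha$ lies in
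$\{F_a\ne 0\}+T_{a,j}^{-1}(G_{kw})$. Then
\[
\int_{\nu>0}\Bigl|\sum_aF_a\Bigr|^{2K}\nu^{1-K}\ll_\delta p^{j\eps}\sum_a\int|F_a|^{2K}.
\]
\end{lemma}

\begin{proof}
For a class $C$ modulo $p^b$, with least residue $a_0$, put $F_C=\sum_{a\in C}F_a$, and let
$\nu_C$ be the contribution to $\nu$ of the residues $a\in C$. Terms with $\nu_C=0$ vanish, and
are omitted below. Let $C'$ run over the subclasses of $C$ modulo $p^{\min\{b+w,j\}}$. The
group $\Lambda=T_{a_0,b}^{-1}(G_{kw})$ is contained in $T_{a,j}^{-1}(G_{kw})$ for each
$a\in C$, so every $\nu_{C'}$ is constant on each coset $\alpha+\Lambda$. The functions
$\rho\mapsto e(-\rho(a_0))F_{C'}(\alpha+\rho)$ on $\Lambda$ descend via $T_{a_0,b}$ to
$G_{kw}$, where they transform as a system of depth at most $w$. With norms taken over
$\alpha+\Lambda$, Lemma \ref{lemma2.1} and H\"older's inequality therefore give
\[
\|F_C\|_{2K}^{2K}\ll p^{j\eps}\Bigl(\sum_{C'}\|F_{C'}\|_{2K}^2\Bigr)^K
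\le p^{j\eps}\nu_C^{K-1}\sum_{C'}\nu_{C'}^{1-K}\|F_{C'}\|_{2K}^{2K}.
\]
We divide by $\nu_C^{K-1}$, integrate over $\alpha$, and take $b=0,w,2w,\ldots$ in turn. There
are $O_\delta(1)$ steps, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma2.3}
Let $1\le i\le j$. For each residue $a$ modulo $p^j$, let $U_a$ be a bounded function on
$\T^k$, invariant under $H_{a,j}$, having no frequency $\bfh$ with $p^{j+i}\mid h_1$. Then
\[
\Bigl\|\sum_aU_a\Bigr\|_{k(k-1)}\ll p^{i+j\eps}\Bigl(\sum_a\|U_a\|_{k(k-1)}^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Each frequency of $U_a$ has the shape (\ref{2.3}), with $c_1=p^vc$, where $v<i$ and
$p\nmid c$. Put $w=\lceil \eps j\rceil$. Restriction of $h_1$ to a residue class is a
contraction on every $L^r$ space. At the cost of a factor $ip^{kw}$, we may therefore suppose
that $v$ is fixed, and that $c\equiv c^*\mmod{p^{kw}}$ for a fixed integer $c^*$ prime to $p$.

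Suppose that $b+w\le j-v$, and consider the residues $a=a_0+p^bt$ in a given class modulo
$p^b$. Regard $\bfh$ as the linear functional on polynomials with $\bfh(1)=0$ and
$\bfh(x^r)=h_r$, and define $\phi(\bfh)\in \Q_p^{k-1}$ by
\[
\phi(\bfh)_l=\frac{\bfh\bigl((x-a_0)^{l+1}\bigr)}{(l+1)c^*p^{bl+j+v}}\quad (1\le l\le k-1).
\]
It follows from (\ref{2.3}) that
\[
\phi(\bfh)=\frac{c}{c^*}\gamma_{k-1}(t)+\sum_{r=2}^k
\frac{c_rp^{(j-b)(r-1)-v}}{c^*r!}\gamma_{k-1}^{(r-1)}(t)\in \Theta^{k-1}_{t,w}.
\]
Thus we may decouple classes modulo $p^b$ into classes modulo $p^{b+w}$ at a cost
$O(p^{w\eps})$. After at most $1/\eps$ steps we reach a modulus exceeding $p^{j-v-w}$, and
Cauchy's inequality separates the individual residues at a further cost $p^{(i+w)/2}$. The total
cost is $O(p^{i+O(j\eps)})$, as required.
\end{proof}

\section{A square function estimate via shifts}
We work with the normalised Weyl sums
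\[
f_m(\alpha)=p^{-m/2}\sum_{0\le x<p^m}e(\alpha(x)).
\]
When $m$ is understood and $j\le m$, put
$f_{a,j}(\alpha)=e(\alpha(a))f_{m-j}(T_{a,j}\alpha)$. These functions form a system of depth
$j$, and
\begin{equation}\label{3.1}
f_{a,i}=p^{(j-i)/2}\E_{b\equiv a\mmod{p^i}}f_{b,j}\quad (0\le i\le j).
\end{equation}
Let $\calE_i$ be the operator that averages over the translations
$\alpha_1\mapsto \alpha_1+b/p^i$, and so projects onto the frequencies with $p^i\mid h_1$.
Define $g_{m,i}=\calE_i|f_m|^2$. Then $g_{m,i}=\E_a|f_{a,i}|^2$ for $i\le m$, and $g_{m,i}=1$
for $i\ge m$.

Now fix $\omega$ with $0<\omega\le 1$, and a natural number $n$. Let $W=W(n,\omega)$ be the
least number with $W\ge 1$ such that
\begin{equation}\label{3.2}
\mes\{|f_m|>\lambda\}\le W(\log \lambda)^\omega\lambda^{-2K}\quad (0\le m\le n,\ \lambda\ge 2).
\end{equation}
This number is finite because $|f_m|\le p^{n/2}$. We shall show that it is bounded
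independently of $n$. No implicit constant in \S\S3--5 depends on $n$ or $\omega$.

\begin{lemma}\label{lemma3.1}
When $m\le n$, $i\ge 0$ and $Y\ge 2$, one has $\mes\{g_{m,i}>Y\}\ll Wp^{-i}Y^{\eps-K}$.
\end{lemma}

\begin{proof}
Consider the operator
\[
D_lU=\E_{0\le a<p^l}(U-\calE_1U)\circ T_{a,l}.
\]
Composition with $T_{a,l}$ carries a frequency $\bfh$ to one whose first two coordinates are
\[
p^lh_1\quad \text{and}\quad p^{2l}h_2+2ap^lh_1.
\]
When $p\nmid h_1$, these coordinates determine $a$ modulo $p^l$. The terms in the average are
thus orthogonal, and $D_l$ has norm at most $p^{-l/2}$ on $L^2$. Its norm on $L^\infty$ is at
most $2$, so by interpolation its norm on $L^r$ is at most $2p^{-l/r}$ for $r\ge 2$.

Take $r=K-\eps$. By (\ref{3.2}) we have $\int|f_{m-l}|^{2r}\ll W$. Moreover, when $l<m$ one has
$g_{m,l}-g_{m,l+1}=D_l|f_{m-l}|^2$. Summing over $l\ge i$, we obtain
$\|g_{m,i}-1\|_r\ll (Wp^{-i})^{1/r}$, and the lemma follows from Markov's inequality.
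\end{proof}

\section{A first large values bound}
We next show that an average of the sums $f_{a,j}$ is rarely made large by terms much larger
than the average itself. We begin with a local estimate.

\begin{lemma}\label{lemma4.1}
When $z_a$ are complex numbers with $|z_a|\le 1$, indexed by the residues modulo $p^j$, one has
\[
\sum_{\rho\in G_j}|\E_az_ae(\rho(a))|^{2K-2}\ll 1.
\]
\end{lemma}

\begin{proof}
By orthogonality, the sum is largest when every $z_a$ is $1$. It is then part of the singular
series of Tarry's problem, which converges for exponents exceeding $K+2$ by a theorem of Hua
(see \cite[Theorem 2.4]{ACK2004}). Since $K\ge 6$, we have $2K-2>K+2$.
\end{proof}

\begin{lemma}\label{lemma4.2}
For each $\eta$ with $0<\eta<1$, there exists $c=c(\eta,k)>0$ with the following property.
Suppose that $j\le m\le n$, and put $M=p^j$. Then whenever $1\le \tau\le M^{1/\eta}$ and
$H\ge M^\eta\tau$, one has
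\[
\mes\bigl\{|\E_af_{a,j}1_{|f_{a,j}|>H}|>\tau\bigr\}\ll_\eta WM^{-K-c}\tau^{-2K}.
\]
\end{lemma}

\begin{proof}
We allow implicit constants to depend on $\eta$, and may suppose that $M$ is large. By
(\ref{3.2}), the set on which some $|f_{a,j}|$ exceeds $M\tau$ has measure
$O(WM^{1+\eps}(M\tau)^{-2K})$, and this is acceptable. After a dyadic dissection, it therefore
suffices to bound the measure of the set on which $|\E_aF_a|>2\tau_0$, where
$\tau_0\asymp \tau/\log M$ and
\[
F_a=f_{a,j}1_{h<|f_{a,j}|\le 2h},\qquad M^\eta\tau\le h\le M\tau .
\]
Here $\mes\{F_a\ne 0\}\ll WM^\eps h^{-2K}$.

Let $\delta>0$ be small in terms of $\eta$ and $k$, and put
\[
i=\lceil 4K\delta j\rceil\quad \text{and}\quad w=\lceil \delta j/(2k^2)\rceil .
\]
Write $F_a=F_a'+F_a''$, where $F_a'$ is the restriction of $F_a$ to the set on which
$g_{m-j,i}(T_{a,j}\alpha)>h^2M^{-2\delta}$. Both parts are systems of depth $j$. By Lemma
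\ref{lemma3.1} we have $\int|F_a'|^{2K}\ll WM^{\eps-2K\delta}$, and so (\ref{2.2}) yields
\begin{equation}\label{4.1}
\int|\E_aF_a'|^{2K}\ll WM^{\eps-K-2K\delta}.
\end{equation}
Let $\nu$ be the function associated with $(F_a'')$ in Lemma \ref{lemma2.2}. That lemma shows
that
\begin{equation}\label{4.2}
\int_{\nu\le M^{1-\delta}}|\E_aF_a''|^{2K}\ll WM^{\eps-K-(K-1)\delta}.
\end{equation}

It remains to consider the set $\calS=\{\nu>M^{1-\delta}\}$. We have
$\nu=\sum_aV\circ T_{a,j}$, where $V$ is the indicator function of $S+G_{kw}$ and
\[
S=\{h<|f_{m-j}|\le 2h\}\cap \{g_{m-j,i}\le h^2M^{-2\delta}\}.
\]
Since $g_{m-j,i}$ is invariant under the translations defining $\calE_i$, we have
$\calE_i1_S\le M^{-2\delta}$ everywhere. Hence
\[
\calE_iV\le p^{k^2w}M^{-2\delta}\le \tfrac12M^{-\delta}.
\]
On putting $U_a=(V-\calE_iV)\circ T_{a,j}$, it follows that $\E_aU_a\ge \frac12M^{-\delta}$ on
$\calS$. These functions satisfy the hypotheses of Lemma \ref{lemma2.3}, and
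$\int|U_a|^{k(k-1)}\ll WM^{\delta}h^{-2K}$. Since $k(k-1)/2=K-k$, we deduce that
\[
\mes \calS\ll WM^{k-K+C\delta}h^{-2K},
\]
where $C$ depends only on $k$.

The set $\calS$ is a union of cosets of $G_j$. By (\ref{2.1}) and Lemma \ref{lemma4.1}, the
proportion of any such coset on which $|\E_aF_a''|>\tau_0$ is $O(M^{-k}(h/\tau_0)^{2K-2})$.
Consequently,
\begin{equation}\label{4.3}
\mes\bigl(\calS\cap \{|\E_aF_a''|>\tau_0\}\bigr)\ll WM^{\eps-K+C\delta}\tau^{-2K}(\tau/h)^2.
\end{equation}
But $\tau/h\le M^{-\eta}$, and we may suppose that $C\delta<\eta$. The lemma now follows from
(\ref{4.1}), (\ref{4.2}) and (\ref{4.3}).
\end{proof}

\section{Further large values estimates}
We turn to averages whose terms are not much larger than the average itself. Here no power can
be saved, and we must avoid decoupling altogether. Put $c_0=(4p)^{-1/2}$.

\begin{lemma}\label{lemma5.1}
Let $J\le j$ and $\Gamma\ge 1$, and let $u$ be a function on $\Z/p^j\Z$ with $|u|\le \Gamma$.
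Then the number of $\rho\in G_j/G_J$ for which
\begin{equation}\label{5.1}
\E_{0\le t<p^J}\bigl|\E_{y\equiv t\mmod{p^J}}u(y)e(\rho(y))\bigr|^2>c_0^2
\end{equation}
is $O(\Gamma^{13k^2})$.
\end{lemma}

\begin{proof}
Put $v_\rho(y)=e(-\rho(y))\E_{z\equiv y\mmod{p^J}}u(z)e(\rho(z))$. Then $|v_\rho|\le \Gamma$,
and with the normalised inner product, (\ref{5.1}) asserts that
$\langle u,v_\rho\rangle>c_0^2$. On writing $\sigma=\rho_1-\rho_2$, we have
\[
|\langle v_{\rho_1},v_{\rho_2}\rangle|\le \Gamma^2\E_t|\E_ze(\sigma(t+p^Jz))|.
\]
Suppose that $\sigma\notin G_{J+b}$. Then some coefficient of the polynomial $p^J\sigma'$ has
denominator exceeding $p^b$. By Lagrange interpolation, the denominator of $p^J\sigma'(t)$ is
thus at least $p^{b/2}$ for all but a proportion $O(p^{-b/(2k)})$ of the values of $t$. This
number is the linear coefficient in the complete sum over $z$. Hua's estimate for complete sums
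\cite[Theorem 7.1]{Vau1997} therefore gives
$\langle v_{\rho_1},v_{\rho_2}\rangle\ll \Gamma^2p^{-b/(3k)}$.

Choose $b$ with $p^b\asymp \Gamma^{12k}$ so that this bound is at most $c_0^2/(2\Gamma^2)$. If
$N$ solutions of (\ref{5.1}) are distinct modulo $G_{J+b}$, then Cauchy's inequality shows that
\[
c_0^4N^2\le \Gamma^2\Bigl\|\sum_\rho v_\rho\Bigr\|^2\le \Gamma^4N+
N^2\Gamma^2\max_{\rho_1\ne \rho_2}|\langle v_{\rho_1},v_{\rho_2}\rangle|.
\]
After increasing $b$ by a bounded amount, the last term is at most $\frac12c_0^4N^2$, whence
$N\ll \Gamma^4$. The number of solutions modulo $G_J$ is consequently
$O(\Gamma^4p^{kb})=O(\Gamma^{13k^2})$.
\end{proof}

\begin{lemma}\label{lemma5.2}
Put $\theta=1/(20k^3)$. Let $L$ be an integer sufficiently large in terms of $k$, put
$\Gamma=p^{\theta L}$, and suppose that $4L\le j\le \Gamma$. Let $(F_a)$ be a system of depth
$j$ with $|F_a|\le \Gamma$, let $A_1,\ldots ,A_k$ be distinct residues modulo $p$, and let $E$
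be the set on which $|F^{(1)}_{A_l}|>1$ for $1\le l\le k$. Then there is an integer $J$ with
$j-2L<J\le j-L$ for which
\[
\mes E\ll p^{-KJ}\E_a\int_{|F_a^{(J)}|>c_0}|F_a^{(J)}|^{2k}.
\]
\end{lemma}

\begin{proof}
We first choose $J$. When $1\le J\le j$, define
\[
B_{J,l}=\E_{a\equiv A_l\mmod{p}}|F_a^{(J)}|^2\quad \text{and}\quad
B_J=B_{J,1}\cdots B_{J,k},
\]
where $a$ runs over residues modulo $p^J$. These functions are invariant under $G_J$ and
non-decreasing in $J$, and $B_J\le \Gamma^{2k}$. By Hensel's lemma, residues
$a_l\equiv A_l\mmod{p}$ are determined modulo $p^J$ by their first $k$ power sums. Thus
(\ref{2.1}) and Parseval's identity give
\begin{equation}\label{5.2}
\sum_{\rho\in G_J}B_1(\alpha+\rho)=p^kB_J(\alpha).
\end{equation}
Next, when $b\le \min\{J,j-J\}$ and $\rho\in G_{J+b}$, one has
\[
F_a^{(J)}(\alpha+\rho)=e(\rho(a))\E_{0\le y<p^b}F^{(J+b)}_{a+p^Jy}(\alpha)e(p^J\rho'(a)y).
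\]
For $a_l\equiv A_l\mmod{p}$, the map $\rho\mapsto (p^J\rho'(a_l))_{1\le l\le k}$ is a
bijection from $G_{J+b}/G_J$ to $(p^{-b}\Z/\Z)^k$. A second application of Parseval's identity
shows that
\begin{equation}\label{5.3}
\sum_{\rho\in G_{J+b}/G_J}B_J(\alpha+\rho)=B_{J+b}(\alpha).
\end{equation}

Let $\calR_J$ be the set on which $B_J>1$ and $B_{J+b}\le p^{b/(2k)}B_J$ for
$0\le b\le j-J$. If $\alpha\in E$, then $B_1(\alpha)>1$. The integers $J$ with
$\alpha\notin \calR_J$ may then be covered greedily by disjoint intervals $[J,J+b)$ with
$B_{J+b}(\alpha)>p^{b/(2k)}B_J(\alpha)$, and these have total length at most
$4k^2\theta L\le L/2$. Hence there exists $J$ with $j-2L<J\le j-L$ for which
$\mes E\le 2\mes(E\cap \calR_J)$. We fix this $J$, write $\calR=\calR_J$ and
$\Phi_a=F_a^{(J)}$, and deduce from (\ref{5.2}) that
\begin{equation}\label{5.4}
\mes E\ll p^{-kJ}\int_\calR B_J.
\end{equation}

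Our goal now is to show that a coset of $H_{a,J}$ typically contains only boundedly many
relevant cosets of $G_J$. When $\rho\in H_{a,J}\setminus G_J$, let $d(\rho,a)$ be the least $d$
for which the polynomial $Q=p^J\rho'$ is integer-valued on the class $a$ modulo $p^d$. Then
$1\le d(\rho,a)\le J$. We need two observations, in which $d=d(\rho,a)$.

(i) When $d_0\le d$, the polynomial $p^{(k-1)(d-d_0)}Q$ is integer-valued on the class $a$
modulo $p^{d_0}$. This holds because $Q(a+p^dx)$ has integral coefficients and degree at most
$k-1$.

(ii) Given $\rho$ and $d$, there are at most $k-1$ classes modulo $p^d$ on which $Q$ is
integer-valued, but on whose enclosing class modulo $p^{d-1}$ it is not. Indeed, if $a$ lies in
such a class, then $Q$ has a zero $z\in \overline{\Q}_p$ with $|z-a|_p<p^{1-d}$, for otherwise
$|Q(x)|_p\le |Q(a)|_p$ throughout the enclosing class. These discs are disjoint for distinct
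classes.

Call a residue $a$ modulo $p^J$ \emph{heavy} for $\alpha$ when
\[
\E_{b\equiv a\mmod{p^d}}|\Phi_b(\alpha)|^2>c_0^2\quad (0\le d\le J).
\]
The other residues form a disjoint union of classes on each of which this inequality fails,
and so they contribute at most $c_0^2$ to $\E_a|\Phi_a(\alpha)|^2$. Put
$D=\lfloor L/k\rfloor$. Call $a$ \emph{exceptional} for $\alpha$ when it is heavy for
$\alpha+\rho$ for some $\rho\in H_{a,J}\setminus G_J$ with $d(\rho,a)>D$.

To count the exceptional residues, fix the value $d>D$ of $d(\rho,a)$, put $d_0=d-D$, and fix
the least residue $a_0$ of $a$ modulo $p^{d_0}$. By (i), the polynomial
$\rho^*=T_{a_0,d_0}\rho$ lies in $G_{J-d_0+(k-1)D}$, and hence in $G_{j-d_0}$. Thus
$\rho\in H_{b,j}$ for every $b\equiv a_0\mmod{p^{d_0}}$. Since $a$ is heavy for $\alpha+\rho$,
it follows from (\ref{2.1}) that $\rho^*$ satisfies (\ref{5.1}), with $J-d_0$ and $j-d_0$ in
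place of $J$ and $j$, and with $u(y)=F_{a_0+p^{d_0}y}(\alpha)$. By Lemma \ref{lemma5.1} there
are $O(\Gamma^{13k^2})$ choices for $\rho^*$ modulo $G_{J-d_0}$. Each determines $Q$ modulo $1$
on the class $a_0$ modulo $p^{d_0}$, and so by (ii) accounts for at most $k-1$ of its $p^D$
subclasses modulo $p^d$. Summing over $d$, we find that the exceptional residues contribute
\[
O\bigl(j\Gamma^{13k^2+2}p^{-D}\bigr)=O\bigl(p^{(14k^2\theta-1/k)L}\bigr)
\]
to $\E_a|\Phi_a(\alpha)|^2$. This is at most $c_0^2$, because $L$ is large.

Call $a$ \emph{good} for $\alpha$ when $\alpha\in \calR$ and $a$ is heavy but not exceptional
for $\alpha$, and let $\chi_a(\alpha)$ be the indicator function of this property. It is
invariant under $G_J$. Since $\E_a|\Phi_a|^2\ge (k/p)B_J^{1/k}$, we have shown that
\begin{equation}\label{5.5}
\E_a\chi_a|\Phi_a|^2\ge p^{-1}B_J^{1/k}\quad \text{on $\calR$.}
\end{equation}

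When $a$ is good for $\alpha$, let $\mu_a(\alpha)$ be the number of $\rho\in H_{a,J}/G_J$ for
which $a$ is good for $\alpha+\rho$ and $B_J(\alpha+\rho)\ge B_J(\alpha)$. Any non-zero $\rho$
counted here has $d=d(\rho,a)\le D$, and by (i) lies in $G_{J+(k-1)d}$. By (\ref{5.3}) and the
definition of $\calR$, at most $p^{d/2}$ elements of $G_{J+(k-1)d}/G_J$ satisfy
$B_J(\alpha+\rho)\ge B_J(\alpha)$. We therefore infer from (ii) that
\[
\E_a\chi_a\mu_a\le 1+k\sum_{d\ge 1}p^{-d/2}\ll 1.
\]
Since $2/(k-1)\le 1$, it follows from (\ref{5.5}) and H\"older's inequality that on $\calR$ one
has
\[
B_J\ll \bigl(\E_a\chi_a\mu_a^{2/(k-1)}\bigr)^{k-1}\E_a\chi_a\mu_a^{-2}|\Phi_a|^{2k}
\ll \E_a\chi_a\mu_a^{-2}|\Phi_a|^{2k}.
\]

Finally, fix $a$. A coset of $H_{a,J}$ comprises $p^{(K-k)J}$ cosets of $G_J$, and $|\Phi_a|$
is constant on it. List those for which $a$ is good in decreasing order of $B_J$. The $t$-th
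has $\mu_a\ge t$, and the list is empty unless $|\Phi_a|>c_0$. Hence
\[
\int_\calR B_J\ll p^{-(K-k)J}\E_a\int_{|\Phi_a|>c_0}|\Phi_a|^{2k},
\]
and the lemma follows on recalling (\ref{5.4}).
\end{proof}

\section{The critical mean value}
We now combine the estimates of \S\S4 and 5.

\begin{theorem}\label{theorem6.1}
Uniformly for $m\ge 0$ and $\lambda\ge 2$, one has
$\mes\{|f_m|>\lambda\}\ll (\log \lambda)^\eps\lambda^{-2K}$. In particular, one has
$J_{s,k}(X)\ll X^s$ for $s<K$, and the bound \eqref{1.3} holds.
\end{theorem}

\begin{proof}
We show that the number $W$ defined by (\ref{3.2}) is $O_\omega(1)$. Let $\xi$ be a positive
number, with $\xi\le 1/5$, to be chosen in terms of $\omega$ and $k$. Suppose that $m\le n$,
and that $\lambda$ is large in terms of $\xi$. We may assume that $\lambda<p^{m/2}$. Put
\[
u=\lfloor 2\log \lambda/\log p\rfloor,\quad L=\lfloor \xi u\rfloor,\quad j=u-L,\quad
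\tau=\tfrac14\lambda p^{-j/2},\quad \Gamma=p^{\theta L}.
\]
Then $j\le m$ and $\tau\asymp p^{L/2}$, and $4L\le j\le \Gamma$.

Suppose that $|f_m(\alpha)|>\lambda$. Since $f_m=p^{-1/2}\sum_Af_{A,1}$, either
$|f_{A,1}(\alpha)|>\lambda\sqrt p/(2k)$ for some $A$, or else
$|f_{A,1}(\alpha)|>\lambda/(2\sqrt p)$ for at least $k$ residues $A$. By (\ref{3.2}) and our
choice of $p$, the first alternative holds on a set of measure at most
\begin{equation}\label{6.1}
2p^{1-K}(2k)^{2K}W(\log \lambda)^\omega\lambda^{-2K}\le
\tfrac14W(\log \lambda)^\omega\lambda^{-2K}.
\end{equation}

To treat the second, write $f_{a,j}=F_a+Z_a$, where
$F_a=f_{a,j}1_{|f_{a,j}|\le \Gamma\tau}$. By (\ref{3.1}), there are $k$ residues $A$ for which
$|F_A^{(1)}+Z_A^{(1)}|>2\tau$. Observe that $|Z_a^{(d)}|$ is obtained by composing $T_{a,d}$
with the modulus of the average in Lemma \ref{lemma4.2}, with $m-d$ and $j-d$ in place of $m$
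and $j$, and with $H=\Gamma\tau$. On taking $d=1$ and $\eta=\theta\xi/2$, we see that for some
$c>0$ depending on $\xi$ and $k$,
\begin{equation}\label{6.2}
\mes\Bigl\{\max_A|Z_A^{(1)}|>\tau\Bigr\}\ll_\xi W\lambda^{-2K-c}.
\end{equation}

It remains to bound the measure of $O(1)$ sets $E$, on each of which $|F_A^{(1)}|>\tau$ for $k$
specified residues $A$. Lemma \ref{lemma5.2}, applied to the system $(F_a/\tau)$, supplies an
integer $J$ with $L\le j-J<2L$ for which
\begin{equation}\label{6.3}
\mes E\ll p^{-KJ}\E_a\int_{|F_a^{(J)}|>c_0\tau}|F_a^{(J)}/\tau|^{2k}.
\end{equation}
By (\ref{3.1}) we have $F_a^{(J)}=p^{(J-j)/2}f_{a,J}-Z_a^{(J)}$. We apply (\ref{3.2}) to the
first term, and Lemma \ref{lemma4.2} with $\eta=\theta/4$ to the second. Thus, when
$c_0\tau\le t\le \Gamma^{1/2}\tau$,
\[
\mes\{|F_a^{(J)}|>t\}\ll WL^\omega p^{-K(j-J)}t^{-2K}.
\]
A dyadic summation shows that the values of $|F_a^{(J)}|$ not exceeding $\Gamma^{1/2}\tau$
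contribute $O(WL^\omega p^{-K(j-J)}\tau^{-2K})$ to the integral in (\ref{6.3}). The same is
true of the larger values, because $|F_a^{(J)}|\le \Gamma\tau$ and $2k\le K$. Consequently,
\begin{equation}\label{6.4}
\mes E\ll WL^\omega p^{-Kj}\tau^{-2K}\ll \xi^\omega W(\log \lambda)^\omega\lambda^{-2K},
\end{equation}
with an implicit constant depending only on $k$.

We choose $\xi$ so small that the sets $E$ together have measure at most
$\frac18W(\log \lambda)^\omega\lambda^{-2K}$. By (\ref{6.1}), (\ref{6.2}) and (\ref{6.4}),
there is then a number $\lambda_0=\lambda_0(k,\omega)$ such that (\ref{3.2}) holds with $W/2$
in place of $W$ whenever $\lambda\ge \lambda_0$. For $2\le \lambda<\lambda_0$ it holds
trivially with $2\lambda_0^{2K}$ in place of $W$. The minimality of $W$ forces
$W\le 2\lambda_0^{2K}$. Since $n$ and $\omega$ are arbitrary, the first conclusion follows.

Now choose $m$ with $p^{m-1}<X\le p^m$. By translation invariance and orthogonality, one has
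$J_{s,k}(X)\le p^{ms}\int|f_m|^{2s}$. The remaining conclusions follow by integrating the
distribution function over $\lambda\le p^{m/2}$.
\end{proof}

\section{Sifting the translates: the proofs of Theorems 1.1 and 1.2}
Let $\calA$, $\calP$ and $\kappa$ be as in Theorem \ref{theorem1.2}. The set of primes is the
special case in which $\calP$ contains every prime and $\kappa=1$. When $t\le K$, let $R_t(X)$
be the number of solutions of (\ref{1.1}) in $\calA\cap [1,X]$, with $s=t$, in which no $x_i$
is equal to any $y_l$.

\begin{lemma}\label{lemma7.1}
One has $R_t(X)\ll X^t(\log X)^{\eps-2t\kappa}$ for $t<K$, and
$R_K(X)\ll X^K(\log X)^{1+\eps-2K\kappa}$.
\end{lemma}

\begin{proof}
Write $f(\alpha)=\sum_{1\le x\le X}e(\alpha(x))$. By H\"older's inequality and (\ref{1.2}), the
number of integral solutions in which two variables on the same side are equal is
\[
\ll \int|f(2\alpha)f(\alpha)^{2t-2}|\,{\rm d}\alpha\le \int|f|^{2t-1}\ll X^{t-1/2+\eps}.
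\]
We may therefore confine attention to solutions with $2t$ distinct coordinates.

Let $\Omega$ be the set of integral solutions $\mathbf a=(a_1,\ldots ,a_{2t})$ having distinct
coordinates in $[0,X)$, the least of which is $0$. By translation invariance, the vectors
$(a_1+z,\ldots ,a_{2t}+z)$, with $\mathbf a\in \Omega$ and $1\le z\le X$, are distinct
solutions of (\ref{1.1}), and they include every solution that remains to be counted. In
particular,
\begin{equation}\label{7.1}
\operatorname{card}\Omega\ll X^{-1}J_{t,k}(2X).
\end{equation}

Fix $\mathbf a\in \Omega$, and put $\Delta=\prod_{i<l}|a_i-a_l|$, so that
$1\le \Delta\le X^{O(1)}$. Let $\calP'$ be the set of primes $\varpi\in \calP$ with
$4t<\varpi\le X^{1/2}$ and $\varpi\nmid \Delta$. If $z>X^{1/2}$ and every $a_i+z$ lies in
$\calA$, then $z$ avoids $2t$ residue classes modulo each prime of $\calP'$. Moreover, since
$\sum_{\varpi\mid \Delta}1/\varpi\le \log\log\log X+O(1)$, we have
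\[
\sum_{\varpi\in \calP'}1/\varpi\ge (\kappa-\eps)\log\log X-O(1).
\]
The upper bound sieve \cite[Theorem 2.2]{HR1974} therefore shows, uniformly in $\mathbf a$,
that the number of admissible $z\le X$ is
\[
\ll X^{1/2}+X\prod_{\varpi\in \calP'}(1-2t/\varpi)\ll X(\log X)^{\eps-2t\kappa}.
\]
The lemma follows from this bound, (\ref{7.1}) and Theorem \ref{theorem6.1}.
\end{proof}

Suppose now that $s\le K$. The number of diagonal solutions of (\ref{1.1}) in
$\calA\cap [1,X]$ is $s!\,A(X)^s+O(A(X)^{s-1})$. Given any other solution, we cancel equal
variables from opposite sides for as long as possible. What remains is a solution counted by
$R_t(X)$ for some $t$ with $1\le t\le s$, and Newton's identities ensure that $t\ge k+1$. By
Lemma \ref{lemma7.1} and the hypothesis $A(X)\gg X(\log X)^{-\kappa}$, the number of
non-diagonal solutions is thus
\begin{equation}\label{7.2}
\ll \sum_{t=k+1}^sA(X)^{s-t}R_t(X)\ll
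A(X)^s\bigl((\log X)^{\eps-(k+1)\kappa}+(\log X)^{1+\eps-K\kappa}\bigr).
\end{equation}
Since $K\kappa>1$, this is $o(A(X)^s)$, and Theorem \ref{theorem1.2} is proved.

For the primes we have $\kappa=1$, and $K-1\ge k+1$ because $k\ge 3$. Hence (\ref{7.2}) gives
the asymptotic formula of Theorem \ref{theorem1.1}. The final assertion of that theorem is
contained in the bound for $R_K(X)$ in Lemma \ref{lemma7.1}.

\begin{thebibliography}{99}

\bibitem{ACK2004}
G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \emph{Trigonometric sums in number
theory and analysis}, de Gruyter, Berlin, 2004.

\bibitem{BB2008}
V. Blomer and J. Br\"udern, \emph{Prime paucity for sums of two squares}, Bull. London Math.
Soc. \textbf{40} (2008), 457--462.

\bibitem{BDG2016}
J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean
value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

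\bibitem{BG2011}
J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear
estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BH2022}
J. Brandes and K. Hughes, \emph{On the inhomogeneous Vinogradov system}, Bull. Aust. Math.
Soc. \textbf{106} (2022), 396--403.

\bibitem{Erd1938}
P. Erd\H os, \emph{On additive properties of squares of primes, I}, Nederl. Akad. Wetensch.
Proc. \textbf{41} (1938), 37--41.

\bibitem{GLY2021}
S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola},
arXiv:2103.09795.

\bibitem{GLYZ2021}
S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling
for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{GIOW2020}
L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the
plane}, Invent. Math. \textbf{219} (2020), 779--830.

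\bibitem{GM2023}
L. Guth and D. Maldague, \emph{A sharp square function estimate for the moment curve in
$\R^n$}, arXiv:2309.13759.

\bibitem{GMW2024}
L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math.
Soc. \textbf{26} (2024), 875--917.

\bibitem{HR1974}
H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, London, 1974.

\bibitem{Hua1965}
L.-K. Hua, \emph{Additive theory of prime numbers}, Amer. Math. Soc., Providence, RI, 1965.

\bibitem{JL2024}
B. Johnsrude and Z. Lin, \emph{Restricted projections and Fourier decoupling in $\Q_p^n$},
arXiv:2406.19473.

\bibitem{LY2026}
Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola},
arXiv:2609.33949.

\bibitem{PS2007}
M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for
associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

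\bibitem{Vau1997}
R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd edition, Cambridge University Press,
1997.

\bibitem{VW1995}
R. C. Vaughan and T. D. Wooley, \emph{On a certain nonary cubic form and related equations},
Duke Math. J. \textbf{80} (1995), 669--735.

\bibitem{VW1997}
R. C. Vaughan and T. D. Wooley, \emph{A special case of Vinogradov's mean value theorem}, Acta
Arith. \textbf{79} (1997), 193--204.

\bibitem{Woo2016}
T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem},
Adv. Math. \textbf{294} (2016), 532--561.

\bibitem{Woo2019}
T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value
theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\bibitem{Woo2023}
T. D. Wooley, \emph{Subconvexity in the inhomogeneous cubic Vinogradov system}, J. London
Math. Soc. (2) \textbf{107} (2023), 798--817.

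\end{thebibliography}
\end{document}
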